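\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1}\ \ }{\hfill$\Box$\bigskip}

\begin{document}

\title{Listing even cycles in quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $k\geq2$, and let $G$ be a graph with $n$ vertices, $m$ edges and $t$
cycles of length $2k$. We show that these cycles can be listed
deterministically in time
\[
O(n^{2}+t).
\]
This solves a problem left open by Jin, Vassilevska Williams and Zhou. For
$k=3$ we also obtain time $O((m^{3/2}+t)\log m)$, improving the exponent $8/5$
of Vassilevska Williams and Westover.

The main tool extends Nikiforov's bound on the sum of the squared degrees from
paths of length two to a suitable family of longer paths.
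\end{abstract}

\section{Introduction}

Graphs are simple and undirected, and subgraphs need not be induced.
Algorithms are deterministic and run on a word RAM. The graph to be listed is
fixed, and implied constants may depend on it. We write $t$ for the number of
its copies, and $\widetilde{O}$ hides logarithmic factors.

Yuster and Zwick \cite{YuZw97} showed that, for each $k$, a cycle $C_{2k}$ can
be detected in time $O(n^{2})$. The corresponding problem for listing is
whether all copies of $C_{2k}$ can be found in time
\begin{equation}
\widetilde{O}(n^{2}+t). \label{goal}
\end{equation}
For $k=2$ this is folklore. Jin, Vassilevska Williams and Zhou \cite{JVZ24}
proved it for $k=3$ and left the longer cycles open. As far as we know, no case
with $k\geq4$ has been settled since. Corollary \ref{cor1} below gives
(\ref{goal}) for all $k$, with no logarithmic factor, in the following stronger
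form:\medskip

\emph{After preprocessing in time $O(n^{2})$, the $2k$-cycles of a graph of
order $n$ can be output without repetition and with constant delay.}\medskip

In terms of the number of edges, Dahlgaard, Knudsen and St\"{o}ckel
\cite{DKS17} detect $C_{2k}$ in time $O(m^{2k/(k+1)})$. For $k=2$, matching
listing algorithms were given in \cite{AKLS23} and \cite{JiXu23}. For $k=3$,
Vassilevska Williams and Westover \cite{VaWe25} obtained time
$\widetilde{O}(m^{8/5}+t)$, and reached the detection exponent only under a
supersaturation conjecture. Nakos, Ngo and Panayi \cite{NNP26} obtained the
exponent $(2k^{2}-k+1)/(k^{2}+1)$ for all $k\geq3$, which is again $8/5$ for
hexagons. Theorem \ref{th2} attains the detection exponent $3/2$
unconditionally. We do not settle the edge version for $k\geq4$.

Our starting point is an argument of Nikiforov \cite{Nik09}. Given a vertex
$x$, let $A$ be its neighborhood and $B$ the set of the remaining vertices. If
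the degrees in $A$ add up to more than a suitable linear function of $|A|$ and
$|B|$, then some path of order $2k-1$ avoids $x$ and has both ends in $A$, and
so closes a $C_{2k}$ through $x$. Summing over $x$, one finds that a
$C_{2k}$-free graph has $O(n^{2})$ paths of length two.

For listing we would like the same bound for paths of every length up to $k$.
This is false: $K_{2,n-2}$ has no cycle longer than four, but has $\Omega(n^{3})$
paths of length four. We therefore single out a family of paths which is rich
enough to generate all $2k$-cycles, and to which Nikiforov's argument still
applies, with $A$ now consisting of paths that start at $x$.

Several other ingredients have known sources. Our basic paths form
representative families in the sense of Monien \cite{Mon85}. Near-basic paths
are analogous to the locally shortest paths of Demetrescu and Italiano
\cite{DeIt04} and to the admissible paths of Conlon, Janzer and Lee
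\cite{CJL21}. Closing a path between two levels back to a root is the method of
Bondy and Simonovits \cite{BoSi74}. Table sizes are charged to cycles already
in \cite{JVZ24}, and our last step is a reverse search in the sense of Avis and
Fukuda \cite{AvFu96}.

\section{Main results}

It costs nothing to treat theta graphs as well. Fix $k\geq2$ and $s\geq2$, and
let $G$ be a graph with vertex set $\{1,\ldots,n\}$. Paths are sequences of
vertices, so they have a direction, and paths of equal length are compared
lexicographically. We use the following terms:\medskip

- an \emph{$\ell$-path} is a path with $\ell$ edges, and it \emph{avoids} a set
$F$ if none of its vertices is in $F$;

- $\Theta$ is the graph formed by $s$ internally disjoint $k$-paths with the
same ends, so that $\Theta=C_{2k}$ for $s=2$;

- $q=s(k-1)+2$ is the order of $\Theta$, and $K=k^{q}$;

- a \emph{frame} is a sequence $(P_{1},\ldots,P_{s})$ of internally disjoint
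$k$-paths of $G$ with a common first vertex and a common last vertex;

- $\Gamma(u)$ is the neighborhood of $u$, and $d(u)=|\Gamma(u)|$.\medskip

Each copy of $\Theta$ is the union of at least one and at most $q!$ frames.

Let $0\leq\ell\leq k$. Call an $\ell$-path $P$ from $u$ to $v$ \emph{basic} if,
for some set $F$ of at most $q-\ell-1$ vertices, $P$ is the least $\ell$-path
from $u$ to $v$ that avoids $F$. In particular, all paths of length $0$ or $1$
are basic. For $2\leq\ell\leq k$, call an $\ell$-path \emph{near-basic} if both
of its subpaths of length $\ell-1$ are basic. Write $\mathcal{B}_{\ell}(u,v)$
and $\mathcal{N}_{\ell}(u,v)$ for the sets of basic and of near-basic
$\ell$-paths from $u$ to $v$.

Everything we need about these paths is collected in one lemma.

\begin{lemma}
\label{le1} Let $2\leq\ell\leq k$.

(A) For all distinct $u,v$ we have
$\mathcal{B}_{\ell}(u,v)\subset\mathcal{N}_{\ell}(u,v)$ and
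$|\mathcal{B}_{\ell}(u,v)|\leq K$, and the first set can be computed from the
second in time $O(1+|\mathcal{N}_{\ell}(u,v)|)$. Each vertex other than $u$ and
$v$ lies on at most $kK^{2}$ members of $\mathcal{N}_{\ell}(u,v)$.

(B) There is a constant $C=C(k,s)$ such that, from any set $\mathcal{Q}$ of
near-basic $\ell$-paths, one can construct at least $|\mathcal{Q}|-Cn^{2}$
distinct frames in time $O(n^{2}+|\mathcal{Q}|)$.
\end{lemma}

Part (B) shows that a graph with $t$ copies of $\Theta$ has at most
$Cn^{2}+q!\,t$ near-basic $\ell$-paths. Every $2$-path is near-basic, so for
$\ell=s=2$ and $t=0$ we recover, with a worse constant, the bound
$\sum d^{2}(u)=O(n^{2})$ of \cite{Nik09}.

Lemma \ref{le1} is proved in Section \ref{sec3}. First we derive the
algorithms.

\begin{theorem}
\label{th1} Let $G$ be a graph of order $n$ with $t$ copies of $\Theta$. Given
$G$ and an integer $\tau\geq1$, one can find $\min\{\tau,t\}$ distinct copies of
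$\Theta$ in time $O(n^{2}+\tau)$.
\end{theorem}

\begin{proof}
Set $\Lambda=q!\,\tau$. It is enough to produce, in the stated time, a list of
frames that contains either all frames or at least $\Lambda$ distinct ones. We
can then replace each frame by its sorted list of edges and remove repetitions
by radix sort.\medskip

\emph{Step 1: the tables.} We compute all sets $\mathcal{N}_{\ell}(u,v)$ and
$\mathcal{B}_{\ell}(u,v)$ for $\ell=2,\ldots,k$ in turn, storing them in arrays
indexed by $(u,v)$. By Lemma \ref{le1}(A), there are $O(n^{2})$ basic paths,
and a basic path can be looked up in constant time.

Suppose that the lengths below $\ell$ are done. One pass through the basic
$(\ell-1)$-paths gives, for every basic $(\ell-2)$-path $M$, the list of
vertices $u$ such that $uM$ is basic and the list of vertices $v$ such that
$Mv$ is basic. Subpaths of basic paths are basic (Lemma \ref{le3} below), so the
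sequences $uMv$ with $u\neq v$ are exactly the near-basic $\ell$-paths, each
obtained once. There is at most one discarded sequence $uMu$ for each basic path
$uM$. Hence, apart from an overhead of $O(n^{2})$, each near-basic path is
generated in constant time.

If their number reaches $Cn^{2}+\Lambda$, we stop and obtain $\Lambda$ distinct
frames from Lemma \ref{le1}(B). Otherwise we extract the basic $\ell$-paths by
Lemma \ref{le1}(A) and continue. So we may assume that all tables have been
completed, in time $O(n^{2}+\tau)$.\medskip

\emph{Step 2: a forest on the frames.} A \emph{position} is an index
$i\in\{1,\ldots,s\}$ together with a subinterval of $\{0,\ldots,k\}$ of length at
least two. It specifies a subpath of $P_{i}$ in every frame. There are at most
$sk^{2}$ positions, and we order them so that shorter ones come first.

Call a frame a \emph{root} if its subpaths at all positions are basic. There
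are at most $K^{s}$ roots with given ends, and we find all roots in time
$O(n^{2})$.

Let $R$ be any other frame. Its \emph{active position} is the first position
at which its subpath $Q$ is not basic. Let $Q$ have length $\ell$ and ends
$u,v$. By the choice of the position, $Q\in\mathcal{N}_{\ell}(u,v)$. The set $F$
of vertices of $R$ outside $Q$ has exactly $q-\ell-1$ elements, and $Q$ avoids
it. Therefore the least $\ell$-path $Q^{\ast}$ from $u$ to $v$ avoiding $F$ is
basic, and it is smaller than $Q$. Replacing $Q$ by $Q^{\ast}$ gives a frame,
which we call the \emph{parent} of $R$.

The active position and the parent can be computed in constant time, since
$Q^{\ast}$ is the least member of $\mathcal{B}_{\ell}(u,v)$ avoiding $F$. Passing
to the parent decreases one of the paths $P_{i}$ and leaves the others
unchanged. Thus every frame descends from a root.\medskip

\emph{Step 3: the search.} We traverse this forest, starting from the roots.
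When visiting a frame $R$, we consider each position at which its subpath is
basic, say a member of $\mathcal{B}_{\ell}(u,v)$, and we try to replace this
subpath by each $Q\in\mathcal{N}_{\ell}(u,v)$. The trial is \emph{successful} if
the result $R^{\prime}$ is a frame. In that case we record $R^{\prime}$. We go on
to visit $R^{\prime}$ only if the current position is its active position and
$R$ is its parent. The roots are recorded too. By Step 2, a complete search
visits every frame exactly once.

A trial fails only if $Q$ contains a vertex of $R$ outside the replaced
subpath. By Lemma \ref{le1}(A), at most $qkK^{2}$ trials fail at each position of
each visited frame. Moreover, every visit to a frame other than a root follows a
successful trial. Hence, at any moment, the time spent is
\begin{equation}
O(1+\text{number of roots}+\text{number of successful trials}). \label{time}
\end{equation}

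On the other hand, a given frame $R^{\prime}$ results from at most $sk^{2}K$
successful trials. Indeed, once the position is chosen, $R$ agrees with
$R^{\prime}$ outside it and has one of at most $K$ basic paths inside it. We stop
when the search is complete, or after $sk^{2}K\Lambda$ successful trials. In the
first case all frames have been recorded, and in the second at least $\Lambda$
distinct ones. By (\ref{time}), the time is $O(n^{2}+\tau)$.
\end{proof}

The next corollary, with $s=2$, solves problem (\ref{goal}).

\begin{corollary}
\label{cor1} All $t$ copies of $\Theta$ in a graph of order $n$ can be listed in
time $O(n^{2}+t)$. Moreover, after preprocessing in time $O(n^{2})$, they can be
output without repetition and with constant delay.
\end{corollary}

\begin{proof}
In round $i=0,1,\ldots$ apply Theorem \ref{th1} with $\tau_{i}=3^{i}n^{2}$, and
use radix sort to discard the copies found in earlier rounds. Round $i$ takes
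time $O(\tau_{i})$. The first round in which Theorem \ref{th1} returns fewer than
$\tau_{i}$ copies has found them all, and is the last. The total time is
$O(n^{2}+t)$.

Since $\tau_{0}+\cdots+\tau_{i-1}<\tau_{i}/2$, every round $i$ except the last
yields at least $\tau_{i}/2$ new copies. Treat round $0$ as preprocessing, and
release the new copies of round $i$ at a suitable constant rate while round
$i+1$ is running. Finally, output the new copies of the last round.
\end{proof}

For sparse graphs we cannot afford to consider all pairs of vertices. Call two
distinct vertices \emph{linked} if they have a common neighbor. The following
bound on linked pairs is proved in Section \ref{sec4}.

\begin{lemma}
\label{le2} Let $G$ have maximum degree at most $\Delta$ and at most $t$
hexagons. Then every set of $N$ vertices contains at most
\[
N\left(\sqrt{22N\Delta}+(36t)^{1/3}\right)
\]
linked pairs.
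\end{lemma}

\begin{theorem}
\label{th2} Let $G$ be a graph with $m\geq2$ edges, no isolated vertices and $t$
hexagons. Its hexagons can be listed in time $O((m^{3/2}+t)\log m)$.
\end{theorem}

\begin{proof}
We first remove the at most $2\sqrt{m}$ vertices of degree greater than
$\sqrt{m}$, using color-coding. By \cite{AYZ95,NSS95}, one can construct in time
$O(n\log n)$ a family of $O(\log n)$ maps $V(G)\rightarrow\{1,\ldots,5\}$ such
that every sequence of five distinct vertices is colored $1,\ldots,5$, in this
order, by one of them.

Fix a vertex $x$ of large degree and one of the maps. Arrange the other
vertices in five layers by color, keeping only neighbors of $x$ in layers $1$
and $5$. For $i=4,3,2,1$, discard the vertices of layer $i$ with no remaining
neighbor in layer $i+1$. This takes time $O(m)$, after which the paths from
layer $1$ through the successive layers to layer $5$ can be listed in constant
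time each. Running through all maps, we find every hexagon through $x$, each
$O(\log m)$ times. We then delete $x$. The total time for all such $x$ is
$O((m^{3/2}+t)\log m)$.

Let $G^{\prime}$ be the remaining graph. For each $\Delta=2,4,8,\ldots$ with
$\Delta\leq2\sqrt{m}$, let $G_{\Delta}$ be the subgraph induced by the vertices of
degree at most $\Delta$ in $G^{\prime}$, and let $A$ be the set of those whose
degree in $G^{\prime}$ exceeds $\Delta/2$. Every hexagon of $G^{\prime}$ lies in
$G_{\Delta}$ and meets $A$ for exactly one $\Delta$. So it suffices to list these
hexagons, for a fixed $\Delta$, in time $O(m^{3/2}+t)$. From now on we work in
$G_{\Delta}$.

Write $a(v)$ for the number of vertices of $A$ linked to $v$. We claim that
\begin{equation}
\sum_{v}a(v)d(v)=O(m^{3/2}+t). \label{sum}
\end{equation}
Set $h=\lceil4m/\Delta\rceil$, so that $|A|\leq h$ and $h\Delta\leq6m$. Order the
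vertices by decreasing degree, and cut the sequence into groups
$V_{1},V_{2},\ldots$ of size $h$, the last one possibly smaller. Let $D_{i}$ be
the largest degree in $V_{i}$. Since $hD_{i+1}\leq\sum_{v\in V_{i}}d(v)$, we have
\[
h\sum_{i}D_{i}\leq h\Delta+2m\leq8m.
\]
Lemma \ref{le2}, applied to $A\cup V_{i}$, gives
\[
\sum_{v\in V_{i}}a(v)\leq4h\left(\sqrt{44h\Delta}+(36t)^{1/3}\right).
\]
Multiplying by $D_{i}$ and summing, we obtain the bound $O(m^{3/2}+mt^{1/3})$.
As $mt^{1/3}\leq m^{3/2}+t$, this proves (\ref{sum}).

Now run the algorithm of Theorem \ref{th1} with $k=3$ and $s=2$, without the
stopping rules, and only on the frames whose first vertex is in $A$. A frame and
its parent have the same first vertex. We therefore need the tables of length
two for all pairs, but the tables of length three only for paths starting in
$A$.

There are at most $2m\Delta\leq4m^{3/2}$ paths of length two. We obtain the
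near-basic $3$-paths starting in $A$ by extending each basic $2$-path starting in
$A$ by one edge in all possible ways, and testing the result. There are at most
$K\sum_{v}a(v)d(v)$ extensions. We keep a list of the nonempty table entries, and
use the standard device \cite[Exercise 2.12]{AHU74} that makes it unnecessary to
initialize the arrays. By (\ref{sum}), the tables and the roots are found in time
$O(m^{3/2}+t)$. There are $O(t)$ successful trials, so by (\ref{time}) the search
obeys the same bound. A final radix sort removes repetitions.
\end{proof}

\section{\label{sec3}Proof of Lemma \ref{le1}}

We prepare the proof with two short lemmas.

\begin{lemma}
\label{le3} Every subpath of a basic path is basic.
\end{lemma}

\begin{proof}
Let $P$ be the least $\ell$-path between its ends that avoids $F$, where
$|F|\leq q-\ell-1$, and let $Q$ be a subpath of length $j$. Add to $F$ the
$\ell-j$ vertices of $P$ outside $Q$. The resulting set $F^{\prime}$ has at most
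$q-j-1$ elements, and $Q$ avoids it. If a smaller $j$-path with the same ends
avoided $F^{\prime}$, then substituting it for $Q$ would give a path smaller than
$P$ and avoiding $F$. Hence $Q$ is basic.
\end{proof}

The second lemma takes the place of Nikiforov's condition for paths with both
ends in $A$ \cite[Lemma 1]{Nik09}. We do not need his sharp coefficients.
Instead, the vertices must be allowed to stand for overlapping sets, and the
conclusion must hold for all but a few edges. For cycles we use only the case in
which $T$ is a path of odd order starting at $a$.

\begin{lemma}
\label{le4} Let $H$ be a bipartite graph with classes $A$ and $B$, and let $D$
be a fixed positive integer. Suppose that each vertex has a label, which is a
nonempty set of at most $k$ elements, and that

(i) adjacent vertices have disjoint labels;

(ii) for every vertex $w$, each element belongs to the labels of at most $D$
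neighbors of $w$.

Let $T$ be a tree of order at most $q$ with a specified edge $ab$. Then for all
but at most
\[
kqD\left(|A|+|B|\right)
\]
edges $\alpha\beta$ of $H$, with $\alpha\in A$, there is an embedding of $T$ in
$H$ that maps $a$ to $\alpha$ and $b$ to $\beta$, and whose vertices have
pairwise disjoint labels. These embeddings can be found in total time linear in
the size of $H$.
\end{lemma}

\begin{proof}
As long as there is a vertex of degree at most $kqD$, delete it. This takes
linear time and removes at most $kqD(|A|+|B|)$ edges. Start with any surviving
edge $\alpha\beta$, whose labels are disjoint by (i), and embed the rest of $T$
in the surviving graph one leaf at a time. At each step the labels already used
contain fewer than $kq$ elements. By (ii), they exclude fewer than $kqD$
neighbors of the vertex to which the new leaf is attached. So a suitable vertex
occurs among its first $kqD$ surviving neighbors, and it is found in constant
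time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le1}]
We treat the two parts in order.\medskip

\textbf{Proof of part (A)}\medskip

The inclusion $\mathcal{B}_{\ell}(u,v)\subset\mathcal{N}_{\ell}(u,v)$ follows from
Lemma \ref{le3}. Set $f=q-\ell-1$. For a set $F$ with $|F|\leq f$, let $P_{F}$ be
the least $\ell$-path from $u$ to $v$ avoiding $F$, if there is one. Form a
rooted tree of sets with root $\varnothing$ as follows: if $|F|<f$ and $P_{F}$
exists, the children of $F$ are the sets $F\cup\{w\}$, where $w$ is an inner
vertex of $P_{F}$. This tree has at most
\[
\sum_{j=0}^{f}(\ell-1)^{j}\leq\ell^{f}\leq K
\]
nodes.

\begin{claim}
\label{cl1} Every member of $\mathcal{B}_{\ell}(u,v)$ equals $P_{F}$ for some node
$F$.
\end{claim}

To see this, let the member be $P_{F^{\ast}}$, where $|F^{\ast}|\leq f$, and take
a largest node $F$ contained in $F^{\ast}$. The path $P_{F}$ exists, since
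$P_{F^{\ast}}$ avoids $F$. If $P_{F}$ contained a vertex $w\in F^{\ast}$, then $w$
would be an inner vertex outside $F$, and $F\cup\{w\}$ would be a larger node
contained in $F^{\ast}$. Hence $P_{F}$ avoids $F^{\ast}$, and so
$P_{F}=P_{F^{\ast}}$.\medskip

Claim \ref{cl1} gives $|\mathcal{B}_{\ell}(u,v)|\leq K$. Each $P_{F}$ is basic, so
it is the least member of $\mathcal{N}_{\ell}(u,v)$ avoiding $F$. Thus at most $K$
scans of $\mathcal{N}_{\ell}(u,v)$ produce $\mathcal{B}_{\ell}(u,v)$.

Finally, suppose that a member of $\mathcal{N}_{\ell}(u,v)$ reaches $w$ after $j$
steps, where $0<j<\ell$. By Lemma \ref{le3}, it consists of a member of
$\mathcal{B}_{j}(u,w)$ followed by a member of $\mathcal{B}_{\ell-j}(w,v)$. There
are at most $K^{2}$ such paths for each $j$, and at most $kK^{2}$ in
all.\medskip

\textbf{Proof of part (B)}\medskip

Fix a vertex $x$, and define a bipartite graph $H_{x}$ as follows. The class $A$
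consists of the $(\ell-1)$-paths that start at $x$ and are initial segments of
members of $\mathcal{Q}$. The class $B$ is $V(G)\setminus\{x\}$. Join $P\in A$ to
$y\in B$ if $Py\in\mathcal{Q}$. The edges of $H_{x}$ correspond to the members of
$\mathcal{Q}$ starting at $x$. All paths in $A$ are basic, and so
\[
|A|+|B|\leq(K+1)n.
\]

Give $P\in A$ the label $V(P)\setminus\{x\}$, and give $y\in B$ the label $\{y\}$.
Condition (i) of Lemma \ref{le4} holds because each $Py\in\mathcal{Q}$ is a path.
Condition (ii) holds with $D=kK^{2}$. Indeed, the neighbors of a member of $A$
have disjoint labels, and for $y\in B$ the condition follows from part (A)
applied to $\mathcal{N}_{\ell}(x,y)$.

Let $T$ consist of $s$ paths of length $k-\ell+1$, called legs, that share one
end, called the center, and are otherwise disjoint. Call the other ends the
feet. The order of $T$ is $s(k-\ell+1)+1\leq q$. Let $a$ be the foot of the first
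leg and $b$ its neighbor. Consider an embedding given by Lemma \ref{le4} that
maps $ab$ to the edge $Py$. The feet are at even distance from each other, so all
of them are mapped into $A$.

Project $H_{x}$ to $G$ by sending each path in $A$ to its last vertex and each
vertex of $B$ to itself. Edges project to edges, and the projection of a vertex
belongs to its label. For each leg, start at $x$, follow the $(\ell-1)$-path that
is the image of its foot, and then follow the projection of the leg up to the
center. This gives $s$ walks of length
\[
(\ell-1)+(k-\ell+1)=k
\]
with common ends. The labels are pairwise disjoint and none contains $x$, so
these walks are internally disjoint paths. They form a frame whose first path
begins with $Py$.

Different members of $\mathcal{Q}$ therefore give different frames. For each $x$
at most $k^{2}qK^{2}(K+1)n$ members are exceptional. Summing over $x$, we obtain
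the required number of frames, with $C=k^{2}qK^{2}(K+1)$. A radix sort of
$\mathcal{Q}$ builds all the graphs $H_{x}$, whose total size is
$O(n^{2}+|\mathcal{Q}|)$, so the time bound follows from Lemma \ref{le4}.
\end{proof}

\section{\label{sec4}Proof of Lemma \ref{le2}}

Write $\rho(x,y)$ for the number of walks of length three from $x$ to $y$, and
set $z_{+}=\max\{z,0\}$. We need a routine estimate.

\begin{lemma}
\label{le5} If $G$ has maximum degree at most $\Delta$ and at most $t$ hexagons,
then
\[
\sum_{(x,y):\,x\neq y}\left(\rho(x,y)-6\Delta\right)_{+}^{2}\leq12t.
\]
\end{lemma}

\begin{proof}
Fix $x\neq y$. At most $\Delta$ of the walks counted by $\rho(x,y)$ have a
prescribed vertex in a prescribed inner place. Hence at most $2\Delta$ of them
fail to be paths, and each path shares an inner vertex with at most $4\Delta$ of
them. So there are at least $(\rho(x,y)-6\Delta)_{+}^{2}$ ordered pairs of
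internally disjoint $3$-paths from $x$ to $y$. Each hexagon accounts for twelve
such pairs in all.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le2}]
Let $U$ be a set of $N\geq1$ vertices. For $u\in U$, let $S(u)$ be the set of
vertices of $U$ linked to $u$, and let $X=\min_{u\in U}|S(u)|$. We shall prove
that
\begin{equation}
X\leq\sqrt{22N\Delta}+(36t)^{1/3}. \label{mindeg}
\end{equation}
The lemma then follows by deleting from $U$ a vertex that attains the minimum
and using induction on $N$. We may assume that $X\geq1$.

For $b\in V(G)$ set $r(b)=|\Gamma(b)\cap U|$, and let $W=\sum_{b}r^{2}(b)$. Since
$W$ counts the walks of length two with both ends in $U$,
\begin{equation}
W\geq\sum_{u\in U}|S(u)|\geq NX. \label{W}
\end{equation}
Let $Z$ be the number of quadruples $(u,b,v,v^{\prime})$ with $u\in U$,
$b\in V(G)$ and $v,v^{\prime}\in\Gamma(b)\cap S(u)$. For every $b$,
\[
\sum_{u\in U}|\Gamma(b)\cap S(u)|=\sum_{v\in\Gamma(b)\cap U}|S(v)|\geq r(b)X,
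\]
and so the Cauchy--Schwarz inequality gives
\begin{equation}
Z\geq WX^{2}/N. \label{Z}
\end{equation}

For each quadruple choose a common neighbor $c$ of $u,v$ and a common neighbor
$c^{\prime}$ of $u,v^{\prime}$, and consider the closed walk
\[
(u,c,v,b,v^{\prime},c^{\prime},u).
\]
Consecutive vertices are distinct, and $u\neq v,v^{\prime}$. So one of the
following three cases occurs.\medskip

\emph{Case (i): the walk is a hexagon.}\medskip

The hexagon, a starting vertex and a direction determine the quadruple. There
are at most $12t$ such quadruples.\medskip

\emph{Case (ii): $v=v^{\prime}$, or $u=b$, or $v=c^{\prime}$, or
$v^{\prime}=c$.}\medskip

If $v=v^{\prime}$, there are at most $W$ choices for $(u,v)$, by (\ref{W}), and
then at most $\Delta$ for $b$. In each of the other three situations there are at
most $W$ choices for $(b,v,v^{\prime})$, and then at most $\Delta$ for $u$, since
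$u$ is respectively equal to $b$, adjacent to $v$, or adjacent to $v^{\prime}$.
This case contributes at most $4\Delta W$.\medskip

\emph{Case (iii): two of $b,c,c^{\prime}$ coincide.}\medskip

Now $u,v,v^{\prime}$ have a common neighbor $w$. Given $w$ and
$v\in\Gamma(w)\cap U$, there are at most $r(w)$ choices for $u$, and at most
$\rho(w,v)$ choices for the walk $(w,v^{\prime},b,v)$. Since $r(w)\leq\Delta$,
\begin{align*}
r(w)\rho(w,v)  &  \leq6\Delta r(w)+\tfrac{1}{2}r^{2}(w)+\tfrac{1}{2}\left(
\rho(w,v)-6\Delta\right)_{+}^{2}\\
&  \leq7\Delta r(w)+\tfrac{1}{2}\left(\rho(w,v)-6\Delta\right)_{+}^{2}.
\end{align*}
Summing over $w$ and $v$ and using Lemma \ref{le5}, we see that this case
contributes at most $7\Delta W+6t$.\medskip

Together with (\ref{Z}), the three cases yield
\[
WX^{2}/N\leq11\Delta W+18t.
\]
If $X^{2}\leq22N\Delta$, then (\ref{mindeg}) holds. Otherwise
$WX^{2}/(2N)\leq18t$, and (\ref{W}) gives $X^{3}\leq36t$. So (\ref{mindeg}) holds
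in this case too, and Lemma \ref{le2} is proved.
\end{proof}

\end{document}
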